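\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, amsfonts, mathrsfs}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{Exponential Growth and $L^2$-Torsion for Endomorphisms of $F_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We show that the mapping torus of an automorphism of the free group $F_n$ has non-zero $L^2$-torsion if and only if the automorphism grows exponentially, as predicted by a conjecture of Clay. For an injective, non-surjective endomorphism, we show that the $L^2$-torsion is non-zero whenever the mapping torus contains no $BS(1,d)$ with $|d|\geq 2$. In particular, it is non-zero for every hyperbolic mapping torus of a free group. The proof constructs a cohomology class of a finite cover that is non-negative on all closed orbits and that cuts out a figure eight. Jensen's inequality then bounds the torsion in terms of the Fuglede--Kadison determinant of $1+x+y$ over $F_2$.
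\end{abstract}

\section{Introduction}

Throughout, $F=F_n$ is a free group of finite rank $n\geq 1$, and $\phi:F\to F$ is an injective endomorphism with mapping torus
$$G_\phi=\langle F,t \mid t^{-1}xt=\phi(x),\ x\in F\rangle .$$
We write $\rho^{(2)}$ for $L^2$-torsion; the definitions are recalled in Section \ref{S.Back}.

For a homeomorphism of a surface, L\"uck and Schick \cite{LS99} identify the $L^2$-torsion of the mapping torus with $-1/6\pi$ times the volume of its hyperbolic pieces. By Thurston's hyperbolization theorem, the torsion is therefore non-zero exactly when the monodromy has a pseudo-Anosov component. The group $G_\phi$ is usually not a 3-manifold group, but $-\rho^{(2)}(G_\phi)$ is still defined, non-negative, and multiplicative in finite covers. It is the natural candidate for the volume of $G_\phi$, and the first question to ask is when it is positive.

In \cite{Cl17} Clay bounds $-\rho^{(2)}(G_\phi)$ from above using a relative train track map for an automorphism $\phi$, and he deduces that the torsion vanishes when $\phi$ grows polynomially; see \cite{AGHK} for generalizations. In \cite{Cl21} he introduces a \emph{chain flare condition} that forces the torsion to be non-zero, and conjectures that it holds whenever $\phi$ grows exponentially. To our knowledge, all previously known cases of non-vanishing come from hyperbolic 3-manifolds, through the theorem of L\"uck and Schick. We prove the non-vanishing in general (Theorem \ref{T.Aut}), by an argument that does not pass through the chain flare condition.

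\begin{theorem}\label{T.Intro1}
Let $\phi$ be an automorphism of $F_n$. Then $\rho^{(2)}(G_\phi)\neq 0$ if and only if $\phi$ grows exponentially.
\end{theorem}

The dynamical study of non-surjective endomorphisms was begun by Reynolds \cite{Re10}, who showed that an irreducible one has a free and simplicial stable tree, and so is represented by an expanding immersion of a graph. Mutanguha proved that the mapping torus is then hyperbolic \cite{Mu20}, and gave a relative form of Reynolds' theorem for all injective, non-surjective endomorphisms \cite{Mu21}. These endomorphisms always grow exponentially. Building on this work, we obtain (Theorem \ref{T.End}):

\begin{theorem}\label{T.Intro2}
Let $\phi:F_n\to F_n$ be injective and non-surjective. Suppose that no power of $\phi$ sends a non-trivial element $w$ to a conjugate of $w^d$ with $|d|\geq 2$. Then $\rho^{(2)}(G_\phi)\neq 0$.
\end{theorem}

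The hypothesis holds if $G_\phi$ contains no $BS(1,d)$ with $|d|\geq2$; in particular it holds if $\phi$ is irreducible and $n\geq 2$. It cannot simply be dropped, since the amenable group $BS(1,2)$ has zero $L^2$-torsion \cite{LT14}. We do not classify the endomorphisms that violate it.

Together, the two theorems give an analog of the positivity of hyperbolic volume (Corollary \ref{C.Hyp}):

\begin{cor}\label{C.Intro}
The $L^2$-torsion is strictly negative for every hyperbolic group of the form $G_\phi$. It is also strictly negative for every $L^2$-acyclic, cubulated hyperbolic group of cohomological dimension two.
\end{cor}

For example, the second statement applies to all non-cyclic, torsion-free, two-generator one-relator $C'(1/6)$ groups, by \cite{Wi04,DL07}.

We now describe the proof. The number $-\rho^{(2)}(G_\phi)$ is the logarithm of the Fuglede--Kadison determinant of $I-A$, where $A$ is a signed, equivariant transition matrix for $\phi$. The difficulty in bounding it from below is cancellation. However, if a cohomology class $\psi$ is non-negative on all closed orbits, then discarding the transitions on which $\psi$ is positive cannot increase the determinant (Lemma \ref{L.Face}). Our main technical result, Proposition \ref{P.Extremal}, produces such a class in a finite cover, with the property that one component of what remains is a figure eight. The determinant of a figure eight is $2/\sqrt3>1$. The class is built from walls in a cubulated hyperbolic quotient of a subgroup of $G_\phi$.

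Several of the ingredients have a history. Faces of the cone of closed orbits go back to Fried \cite{Fr82}. They were used by Hadari \cite{Ha20}, and together with virtual specialness by Liu \cite{Li20}, to find homological eigenvalues off the unit circle in finite covers. Those results do not give lower bounds for $L^2$-determinants, which requires control of an entire non-abelian piece of a face. Lemma \ref{L.Face} is a form of Arveson's Jensen inequality \cite{Ar67}, and is close to the study of the leading coefficient of the $L^2$-Alexander torsion in \cite{Li17,BFH22}. Dehn filling a mapping torus to reach a virtually free-by-cyclic hyperbolic group is a technique used in \cite{DHKT}.

\subsection{Organization}

Section \ref{S.Back} is expository. In Section \ref{S.Transition} we express the torsion in terms of a labelled directed graph and prove the determinant inequalities. Section \ref{S.Extremal} constructs the class $\psi$; it concerns arbitrary cubulated hyperbolic groups and can be read independently of Section \ref{S.Transition}. In Section \ref{S.Criterion} we combine the two to get a criterion for non-vanishing (Theorem \ref{T.Criterion}), which applies at once to irreducible non-surjective endomorphisms. The criterion is verified for automorphisms in Section \ref{S.Aut} and for non-surjective endomorphisms in Section \ref{S.End}.

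\section{Background}\label{S.Back}

\subsection{Mapping Tori}\label{SS.Tori}

The \emph{height} is the homomorphism $\chi:G_\phi\to\Z$ with $\chi(F)=0$ and $\chi(t)=1$. The group $G_\phi$ is torsion-free and residually finite \cite{BS05}. The mapping torus of any cellular self-map of a finite graph inducing $\phi$ is a finite $K(G_\phi,1)$. Composing $\phi$ with an inner automorphism does not change $G_\phi$, and $G_{\phi^k}$ has index $k$ in $G_\phi$. If $N\leq F$ and $\phi(N)\leq N$, then $G_{\phi|N}$ is the subgroup $\langle N,t\rangle$, which has finite index when $N$ does.

We say that $\phi$ \emph{grows exponentially} if the cyclically reduced length of $\phi^k(x)$ grows exponentially in $k$ for some $x\in F$. An automorphism that does not grow exponentially grows polynomially, and then it has a non-trivial periodic conjugacy class \cite{BH92,Le09}.

We say that $\phi$ has an \emph{invariant circle} if $\phi^m(w)$ is conjugate to $w^d$ for some $w\neq1$, $m\geq1$ and $d\in\Z$. The circle is \emph{expanding} if $|d|\geq2$, and in that case $G_\phi$ contains $BS(1,d)$ \cite{Ka00}. The following is due to Brinkmann for automorphisms, to Kapovich \cite{Ka00} for immersions of roses, and to Mutanguha in general.

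\begin{theorem}\label{T.Hyp}\cite[Theorem 5.2.7]{Mu21}
The group $G_\phi$ is hyperbolic if and only if $\phi$ has no invariant circle.
\end{theorem}

\subsection{Free Splittings}

A \emph{free splitting} of $F$ is an action on a non-degenerate simplicial tree $T$ with trivial edge stabilizers and finitely many orbits of edges. The stabilizer of a vertex $v$ is a free factor, denoted $F_v$. A \emph{direction} at $v$ is an oriented edge starting at $v$, and a \emph{turn} is a pair of distinct directions at one vertex. The group $F$ acts freely on the set of directions.

A \emph{representative} of $\phi$ is a map $f:T\to T$ that sends vertices to vertices and edges to non-trivial edge paths, and that satisfies $f(xp)=\phi(x)f(p)$. It induces a map $Df$ on directions. It is a \emph{train track} if every $f^k$ is injective on every edge. In that case a turn is \emph{taken} if it is crossed by some path $f^k(e)$, where $e$ is an edge. The map $Df$ sends taken turns to taken turns.

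Let $Y=T/F$ be the quotient graph, and let $L\lhd F$ be generated by the groups $F_v$. Then $T/L$ is the universal cover of $Y$, and $\pi_1Y=F/L$. A representative $f$ descends to $\bar f:Y\to Y$. Since $\phi(F_v)\leq F_{f(v)}$, the endomorphism $\phi$ descends to an endomorphism $\bar\phi$ of $F/L$, which is induced by $\bar f$.

\subsection{Determinants and $L^2$-Torsion}\label{SS.Det}

Our reference is \cite{Lu02}. Let $G$ be a group, and let $\tr$ be the unnormalized trace on square matrices over its von Neumann algebra. The (regular) \emph{Fuglede--Kadison determinant} of such a matrix $M$ is
$$\Delta_G(M)=\lim_{\epsilon\to0^+}\exp\left(\tfrac12\tr\log(M^*M+\epsilon)\right)\in[0,\infty).$$
If $\Delta_G(M)>0$, then $M$ is a weak isomorphism of determinant class. We use the following standard properties; see \cite[Theorem 3.14]{Lu02}.
\begin{itemize}
\item $\Delta_G$ is multiplicative, and the determinant of a block triangular matrix is the product of the determinants of its diagonal blocks.
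\item If $M$ has entries in $\mathbb{C}H$ for a subgroup $H\leq G$, then $\Delta_G(M)=\Delta_H(M)$.
\item Restriction to a subgroup of index $k$ raises the determinant to the power $k$.
\end{itemize}

The $L^2$-\emph{torsion} of a finite $L^2$-acyclic complex of determinant class is $-\sum_p(-1)^p\log\det\partial_p$, where the $\partial_p$ are the boundary maps of the $L^2$-chain complex of the universal cover. For residually finite fundamental groups it is a homotopy invariant \cite[Theorem 13.3 and Lemma 13.6]{Lu02}, and it is multiplicative in finite covers. Computing it on a finite $K(G,1)$ defines $\rho^{(2)}(G)$. We put
$$\tau(\phi):=-\rho^{(2)}(G_\phi).$$
That this is defined and non-negative will be seen again in Proposition \ref{P.Formula}.

We need the value of one determinant.

\begin{lemma}\label{L.Three}\cite{BA22}
If $x,y$ is a basis of $F_2$, then $\Delta_{F_2}(1\pm x\pm y)=2/\sqrt3$ for every choice of signs.
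\end{lemma}

Indeed, the signs are removed by a trace-preserving automorphism. If $u=1+x+y$, then $\left(\begin{smallmatrix}0&u\\u^*&0\end{smallmatrix}\right)$ is the adjacency operator of the trivalent tree. The integral of $\log|s|$ against its spectral measure $\frac{3\sqrt{8-s^2}}{2\pi(9-s^2)}ds$ is $\frac12\log\frac43$.

\subsection{Cubulated Hyperbolic Groups}

A group is \emph{cubulated} if it acts freely and cocompactly on a CAT(0) cube complex; such a group is torsion-free.

\begin{theorem}\label{T.HW}\cite{HW15,HW16}
Suppose that $G_\phi$ is hyperbolic. If $\phi$ is an automorphism, or if $\phi$ is induced by a train track map of a finite graph with irreducible transition matrix, then $G_\phi$ is cubulated.
\end{theorem}

\begin{theorem}\label{T.Sep}\cite{Ag13,HaW08,Mi06}
Let $Q$ be a cubulated hyperbolic group, and let $K_1,K_2\leq Q$ be quasiconvex. If $g\notin K_1K_2$, then $g\notin K_1K_2N$ for some finite index $N\lhd Q$.
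\end{theorem}

In particular, quasiconvex subgroups of $Q$ are separable. Recall also that in a torsion-free hyperbolic group, the centralizer of a non-trivial element is cyclic and malnormal.

\section{Transition Graphs}\label{S.Transition}

\subsection{Labelled Digraphs}

\begin{defn}
A \emph{$G$-labelled digraph} $D$ is a finite directed graph in which each arrow $\sigma:i\to j$ has a label $g_\sigma\in G$ and a sign $\epsilon_\sigma=\pm1$. We put
$$A(D)_{ij}=\sum_{\sigma:i\to j}\epsilon_\sigma g_\sigma,\qquad \Delta(D)=\Delta_G(I-A(D)).$$
\end{defn}

Paths in $D$ are always directed. The label of a path is the product of the labels of its arrows, and we evaluate homomorphisms on paths through their labels. By block triangularity, $\Delta(D)$ is the product of the numbers $\Delta(C)$ over the strongly connected components $C$ of $D$.

\begin{lemma}\label{L.Face}
Let $\psi:G\to\Z$ be a homomorphism that is non-negative on every closed path of $D$. There is a subgraph $D_0\subseteq D$, containing all the vertices, such that:
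\begin{enumerate}
\item[(i)] the closed paths of $D_0$ are exactly the closed paths of $D$ on which $\psi$ vanishes;
\item[(ii)] $\Delta(D)\geq\Delta(D_0)$.
\end{enumerate}
In particular, if $\psi$ is positive on every non-trivial closed path, then $\Delta(D)\geq1$.
\end{lemma}

\begin{proof}
Let $p(i)$ be the minimum of $\psi$ over all paths ending at $i$, including the trivial one. It is finite by hypothesis. For $\sigma:i\to j$ put $w(\sigma)=p(i)+\psi(g_\sigma)-p(j)\geq0$. Let $D_0$ consist of the arrows with $w(\sigma)=0$. Then (i) is clear.

For $z\in\mathbb{C}$, define $M=M(z)$ by
$$M_{ij}=\delta_{ij}-\sum_{\sigma:i\to j}z^{w(\sigma)}\epsilon_\sigma g_\sigma .$$
Thus $M(1)=I-A(D)$ and $M(0)=I-A(D_0)$. Fix $\epsilon>0$, and put $P=M^*M+\epsilon$ and $h(z)=\tr\log P$. Since $M$ is polynomial in $z$, writing $M'=dM/dz$ we have $\bar\partial h=\tr(P^{-1}M'^*M)$, and
$$\partial\bar\partial h=\tr\left(M'P^{-1}M'^*\,(I-MP^{-1}M^*)\right).$$
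This is the trace of a product of two positive operators, so $h$ is subharmonic.

If $|\zeta|=1$, then $g\mapsto\zeta^{\psi(g)}g$ extends to a trace-preserving automorphism of the von Neumann algebra. Applying it to $M(z)$ and then conjugating by the diagonal unitary with entries $\zeta^{p(i)}$ gives $M(\zeta z)$. So $h$ is constant on the unit circle, and hence $h(0)\leq h(1)$. Letting $\epsilon\to0$ proves (ii).

In the last statement $D_0$ has no non-trivial closed path, so $\Delta(D_0)=1$.
\end{proof}

\begin{lemma}\label{L.Eight}
Let $\chi,\psi:G\to\Z$ be homomorphisms, with $\chi>0$ and $\psi\geq0$ on all non-trivial closed paths of $D$. Let $\alpha,\beta$ be closed paths at a vertex $v$ whose labels freely generate a free group of rank two. Suppose that the closed paths at $v$ on which $\psi$ vanishes are exactly the concatenations of copies of $\alpha$ and $\beta$. Then $\Delta(D)\geq2/\sqrt3$.
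\end{lemma}

\begin{proof}
Let $D_0$ be given by Lemma \ref{L.Face} for $\psi$, and let $C$ be its strongly connected component containing $v$. Every other component has determinant at least $1$, by Lemma \ref{L.Face} applied to $\chi$. So $\Delta(D)\geq\Delta(C)$.

A first return path to $v$ in $C$ is a concatenation of copies of $\alpha$ and $\beta$, so it is $\alpha$ or $\beta$. Conversely, $\alpha$ and $\beta$ are concatenations of first return paths in $C$, so by freeness they are themselves first return paths. A non-trivial closed path in $C\setminus\{v\}$ would produce infinitely many first return paths, so there is none. Hence $B=A(C\setminus\{v\})$ is strictly triangular for some ordering of the vertices. Therefore $\Delta_G(I-B)=1$, and $(I-B)^{-1}=\sum_kB^k$ is a finite sum.

The Schur complement of $I-B$ in $I-A(C)$ is thus $1$ minus the sum of the signed labels of the first return paths. This is $1\pm x\pm y$, where $x,y$ are the labels of $\alpha,\beta$. Lemma \ref{L.Three} gives $\Delta(C)=2/\sqrt3$.
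\end{proof}

Let $G'\leq G$ have finite index, and fix a set of right coset representatives containing $1$. The \emph{cover} $D'$ of $D$ is the $G'$-labelled digraph with vertices $(x,i)$, where $x$ is a representative and $i$ is a vertex of $D$. An arrow $\sigma:i\to j$ lifts to an arrow $(x,i)\to(x',j)$, where $G'x'=G'xg_\sigma$, with the same sign and with label $xg_\sigma x'^{-1}$. A closed path at $(x,i)$ therefore has label $xgx^{-1}$, where $g$ is the label of its projection. The matrix $A(D')$ is the restriction of $A(D)$ to $G'$, so
\begin{equation}\label{E.Cover}
\Delta(D')=\Delta(D)^{[G:G']}.
\end{equation}

\subsection{The Transition Graph of a Representative}

Let $f:T\to T$ be a representative of $\phi$. Choose oriented edges $e_1,\dots,e_m$ of $T$, one from each orbit of edges. The \emph{transition graph} $D_f$ is the $G_\phi$-labelled digraph with vertices $1,\dots,m$ and with one arrow $i\to j$, labelled $tx$, for each crossing of an edge $xe_j$ by the path $f(e_i)$. The sign records the direction of the crossing. Every label has height one, and
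$$tx_1tx_2\cdots tx_k=t^k\phi^{k-1}(x_1)\phi^{k-2}(x_2)\cdots x_k .$$
It follows that the paths of length $k$ starting at $i$ correspond bijectively to the edge crossings of the untightened path $f^k(e_i)$. A crossing of $ye_j$ corresponds to a path ending at $j$ with label $t^ky$.

The formula in the next result is standard; compare \cite{Cl17}.

\begin{prop}\label{P.Formula}
We have $\tau(\phi)\geq\log\Delta(D_f)\geq0$. If $F$ acts freely on $T$, then $\tau(\phi)=\log\Delta(D_f)$.
\end{prop}

\begin{proof}
Lemma \ref{L.Face}, applied to $\chi$, shows that every subgraph of $D_f$ has determinant at least $1$.

Suppose that the action is free. Let $X$ be the mapping torus of $\bar f$, and let $X_0\subseteq X$ be the mapping torus of the restriction of $\bar f$ to the vertices. Each component of $X_0$ is homotopy equivalent to a circle of non-zero height, so it is $\pi_1$-injective and $L^2$-acyclic, with zero torsion. The relative chain complex of $(X,X_0)$ over $\Z G_\phi$ is concentrated in degrees $2$ and $1$, and its differential is $I-A(D_f)$. The sum formula \cite[Theorem 3.35]{Lu02} shows that $X$ is $L^2$-acyclic and that $\tau(\phi)=\log\Delta(D_f)$.

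In general, blow up each vertex $v$ of $T$ equivariantly to a Cayley tree of $F_v$. This gives a free action. Lift $f$ to a representative $f'$ that sends the tree over $v$ into the tree over $f(v)$. Then $D_f$ is the full subgraph of $D_{f'}$ on the old edges, and no arrow leads from a new edge to an old one. By block triangularity, $\Delta(D_{f'})\geq\Delta(D_f)$.
\end{proof}

\begin{lemma}\label{L.Reduce}
In each of the following cases, $\tau(\phi')>0$ implies $\tau(\phi)>0$:
\begin{enumerate}
\item[(i)] $\phi'$ is a positive power of $\phi$ composed with an inner automorphism;
\item[(ii)] $\phi'$ is the restriction of $\phi$ to a finite index subgroup $N$ with $\phi(N)\leq N$;
\item[(iii)] $\phi'$ is the restriction of $\phi$ to a non-trivial free factor $F'$ with $\phi(F')\leq F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii), $G_{\phi'}$ has finite index in $G_\phi$. In (iii), represent $\phi$ on a rose in which $F'$ is carried by an invariant subrose. Then $I-A(D_f)$ is block triangular. One diagonal block has entries in $\Z G_{\phi'}$ and computes $\tau(\phi')$, and the other has determinant at least $1$.
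\end{proof}

\section{Extremal Free Subgroups}\label{S.Extremal}

This section is devoted to the following result. For a subset $S$ of a group, $S^*$ denotes the monoid generated by $S$.

\begin{prop}\label{P.Extremal}
Let $Q$ be a cubulated hyperbolic group, let $\chi:Q\to\Z$ be a homomorphism, and let $S\subseteq\chi^{-1}(1)$ be finite. Let $a\neq b$ be elements of $S^*$ with $\chi(a)=\chi(b)$. Then there are positive words $\alpha,\beta$ in $a,b$ that freely generate a free group $H$ of rank two, a finite index subgroup $Q'\leq Q$ containing $H$, and a homomorphism $\psi:Q'\to\Z$ vanishing on $H$, such that:
\begin{enumerate}
\item[(i)] $\psi(g)\geq0$ for every $g\in Q'$ that is conjugate in $Q$ to an element of $S^*$;
\item[(ii)] if $g\in Q'\cap S^*$ and $\psi(g)=0$, then $g\in\{\alpha,\beta\}^*$.
\end{enumerate}
\end{prop}

We will obtain $\psi$ by subtracting from $\chi$ a weighted count of crossings of two walls in a finite cover. The weights are chosen so that the count agrees with $\chi$ on $H$. The cover is chosen so that, away from $H$, the walls are too far apart for the count to keep up with $\chi$.

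Fix a finite generating set of $Q$ that contains $S$ and on which $|\chi|\leq1$. Let $|\cdot|$ be the word length, and let $B(R)$ be the ball of radius $R$ about $1$. The \emph{defect} of $g\in Q$ is
$$\delta(g)=|g|-\chi(g).$$
It satisfies $0\leq\delta(g)\leq2|g|$. It is subadditive, it is additive along geodesics, and it vanishes on $S^*$.

The elements $a$ and $b$ do not commute, since otherwise they would lie in a cyclic group on which $\chi$ is injective. The same then holds for $a^k$ and $b^k$, for $k\geq1$, so we are free to replace $a,b$ by these powers.

\subsection{A Tree of Walls}

\begin{lemma}\label{L.Tree}
There is a finite index subgroup $Q_0\leq Q$ that acts without inversions on a simplicial tree $\mathscr{T}$, with one orbit of edges, such that:
\begin{enumerate}
\item[(i)] edge stabilizers are quasiconvex;
\item[(ii)] only the identity fixes two distinct edges;
\item[(iii)] some positive power of $a$ lies in $Q_0$ and is hyperbolic in $\mathscr{T}$.
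\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ act freely and cocompactly on a CAT(0) cube complex. There is a half-space $\mathfrak{h}$, bounded by a hyperplane $W$, with $a^k\mathfrak{h}\subsetneq\mathfrak{h}$ for some $k\geq1$; see \cite[Section 2]{CS11}. The stabilizer $K$ of $\mathfrak{h}$ acts cocompactly on $W$, so it is quasiconvex.

Only finitely many double cosets $KgK$ satisfy $gW\cap W\neq\emptyset$, by cocompactness. Only finitely many satisfy $K\cap gKg^{-1}\neq1$, by \cite{GMRS}. Since $K$ is separable, some finite index subgroup $Q_0\geq K$ avoids all of these double cosets other than $K$. The $Q_0$-translates of $W$ are then pairwise disjoint, and we let $\mathscr{T}$ be the dual tree. Properties (i) and (ii) hold by construction. A power of $a^k$ lies in $Q_0$ and maps a half-tree properly into itself, which gives (iii).
\end{proof}

From now on we assume that $a,b\in Q_0$ and that $a$ is hyperbolic in $\mathscr{T}$.

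\subsection{The Free Subgroup}

\begin{lemma}\label{L.Schottky}
There are positive words $\alpha,\beta$ in $a,b$, a finite index subgroup $Q_1\leq Q_0$ containing them, a vertex $o\in\mathscr{T}$, and edges $e_\alpha,e_\beta$ in distinct $Q_1$-orbits, such that:
\begin{enumerate}
\item[(i)] $\alpha,\beta$ freely generate a quasiconvex subgroup $H$;
\item[(ii)] the reduced word of any $h\in H$ contains at most $\delta(h)$ letters $\alpha^{-1},\beta^{-1}$;
\item[(iii)] the segment $[o,\alpha o]$ contains exactly one edge of $Q_1\{e_\alpha,e_\beta\}$, namely $e_\alpha$, and likewise for $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a^\pm$ be the ends of the axis of $a$. Suppose that $g\in Q_0$ sends one of these ends to one of these ends. Then $a$ and $gag^{-1}$ fix a common end, so their commutator fixes a ray and is trivial. By malnormality of centralizers, $g$ commutes with $a$. Neither $b$ nor $b^2$ commutes with $a$, so the four ends $a^+$, $a^-$, $ba^+$ and $b^{-1}a^-$ are distinct.

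Fix a vertex $o$. We regard half-trees as sets of vertices. Let $U$ be a half-tree that contains the end $a^+$ and is bounded by an edge of the axis of $a$. For large $k$ the half-trees
$$U_\alpha^+=a^kU,\quad U_\alpha^-=a^{-k}U^c,\quad U_\beta^+=ba^kU,\quad U_\beta^-=b^{-1}a^{-k}U^c$$
are pairwise disjoint and miss $o$. The element $\alpha_0=a^{2k}$ sends the complement of $U_\alpha^-$ onto $U_\alpha^+$, and $\beta_0=ba^{2k}b$ sends the complement of $U_\beta^-$ onto $U_\beta^+$. By ping-pong, $\alpha_0,\beta_0$ freely generate a group $H_0$, and $d(o,ho)$ is at least the length of $h$ in this basis. The orbit map $Q_0\to\mathscr{T}$ is Lipschitz, so $H_0$ is undistorted in $Q$.

By the Morse lemma there is a constant $C_0$ with the following property. If $1=h_0,\dots,h_l=h$ are the prefixes of a reduced word in $\alpha_0,\beta_0$, then there are vertices $1=z_0,\dots,z_l=h$, lying in this order on a geodesic of $Q$, with $d(h_i,z_i)\leq C_0$. Fix $m>2C_0$, and put $\alpha=\alpha_0^m$ and $\beta=\beta_0^m$. Then (i) holds.

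A letter $\alpha^{-1}$ or $\beta^{-1}$ of $h\in H$ occupies an interval $[i,i+m]$ of indices, with $\chi(h_i^{-1}h_{i+m})\leq-m$. Thus $\chi(z_i^{-1}z_{i+m})<0$, and so $\delta(z_i^{-1}z_{i+m})\geq1$. Since the defect is non-negative and additive along geodesics, (ii) follows.

Replace $U_\alpha^+$ by $\alpha_0^{m-1}U_\alpha^+$ and $U_\beta^+$ by $\beta_0^{m-1}U_\beta^+$, so that the four half-trees are ping-pong sets for $\alpha,\beta$. Let $\Omega$ be the subtree complementary to all four, and let $e_\alpha,e_\beta$ be the edges bounding $U_\alpha^+,U_\beta^+$. The $H$-translates of $\Omega$ are pairwise disjoint. The edge $e_\alpha$ joins $\Omega$ to $\alpha\Omega$, and $e_\beta$ joins $\Omega$ to $\beta\Omega$. Hence $He_\alpha\neq He_\beta$, and (iii) holds with $H$ in place of $Q_1$.

Consider the finitely many pairs $(\varepsilon,e)$ where $\varepsilon$ is an edge of $[o,\alpha o]\cup[o,\beta o]$, $e\in\{e_\alpha,e_\beta\}$, and $\varepsilon\notin He$. For each, write $\varepsilon=ge$ with $g\in Q_0$, so that $g\notin H\Stab(e)$. Theorem \ref{T.Sep} gives a finite index $N\lhd Q_0$ with $g\notin NH\Stab(e)$ for all of these pairs. The subgroup $Q_1=NH$ is as required.
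\end{proof}

Orient $e_\alpha$ and $e_\beta$ away from $o$, and extend the orientations $Q_1$-equivariantly. For $g\in Q_1$, let $r(g)\in H$ be the word read along $[o,go]$, where a crossing of an edge of $Q_1e_\alpha$ reads $\alpha^{\pm1}$ according to its direction, and similarly for $\beta$. Then $r:Q_1\to H$ is a homomorphism that kills all edge stabilizers. By Lemma \ref{L.Schottky}(iii), it is the identity on $H$.

\subsection{Separating the Walls}

The next lemma says that, in a suitable finite cover, two of the chosen walls can come close to each other only near a copy of $H$. It is important that the set $J$ does not depend on $Q''$.

\begin{lemma}\label{L.Pairs}
For every finite set $\Theta$ of edges of $\mathscr{T}$ there is a finite set $J\subseteq Q_1$ with the following property. If $H\leq Q''\leq Q_1$ and $Q''$ has finite index, then there is a finite index subgroup $Q'$, with $H\leq Q'\leq Q''$, such that for $g\in Q_1\setminus Q''J$ the set $g\Theta$ contains at most one edge of $Q'\{e_\alpha,e_\beta\}$.
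\end{lemma}

\begin{proof}
Consider the finitely many \emph{configurations}, each consisting of distinct edges $\varepsilon_1,\varepsilon_2\in\Theta$ and edges $e_1,e_2\in\{e_\alpha,e_\beta\}$ with $\varepsilon_i\in Q_1e_i$. Let $K_i$ be the stabilizer of $\varepsilon_i$ in $Q_1$. It is quasiconvex and lies in $\ker r$, and $K_1\cap K_2=1$. Since $Q_1=H\ker r$, we may choose $g_i\in\ker r$ with $g_i\varepsilon_i\in He_i$. If $g_1K_1\cap g_2K_2\neq\emptyset$, we choose $g_1=g_2$ in this intersection and put this element into $J$. This defines $J$.

Given $Q''$, let $N''$ be its normal core in $Q_1$. We choose a finite index $N\lhd Q_1$, contained in $N''$, such that for every configuration:
\begin{enumerate}
\item[(a)] if $g_1K_1\cap g_2K_2=\emptyset$, then $g_2^{-1}g_1\notin K_2K_1N$;
\item[(b)] $K_1\cap K_2N\subseteq N''$.
\end{enumerate}
Theorem \ref{T.Sep} gives (a) directly. For (b) we argue as in \cite{Mi23}. Put $K_1''=K_1\cap N''$. Since $K_1\cap K_2=1$, the finitely many representatives $k$ of the non-trivial cosets $K_1''k$ in $K_1$ lie outside $K_1''K_2$. By Theorem \ref{T.Sep} we may arrange that they lie outside $K_1''K_2N$, and this implies (b).

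Put $Q'=H(N\cap\ker r)$, which has finite index and lies in $Q''$. Suppose that $g\in Q_1$ and that $g\Theta$ contains two edges of $Q'\{e_\alpha,e_\beta\}$. Then for some configuration we have $g\varepsilon_i\in Q'e_i$ for $i=1,2$, and so
$$g=h_1n_1g_1k_1=h_2n_2g_2k_2,\qquad h_i\in H,\quad n_i\in N\cap\ker r,\quad k_i\in K_i .$$
Applying $r$ gives $h_1=h_2$. Hence $g_1k_1\equiv g_2k_2$ modulo $N$. By (a) we have $g_1=g_2\in J$, and then by (b) we have $k_1\in N''$. Therefore $g=h_1n_1(g_1k_1g_1^{-1})g_1\in Q''J$.
\end{proof}

\subsection{The Character}

\begin{proof}[Proof of Proposition \ref{P.Extremal}]
Let $\mathcal{Y}\ni1$ be a set of representatives for the cosets $Q_1y$ in $Q$. Define $\pi:Q\to\mathscr{T}$ by $\pi(gy)=go$, for $g\in Q_1$ and $y\in\mathcal{Y}$. This map is $Q_1$-equivariant and Lipschitz. Put $M=\max\{\chi(\alpha),\chi(\beta)\}$.

Let $Q'$ be a finite index subgroup with $H\leq Q'\leq Q_1$, to be chosen below. Give the oriented edges in $Q'e_\alpha$ weight $\chi(\alpha)$, give those in $Q'e_\beta$ weight $\chi(\beta)$, and give all other edges weight $0$. Let $c(v)$ be the signed sum of the weights along $[o,v]$, and put
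$$u(x)=\chi(x)-c(\pi(x)),\qquad x\in Q.$$
The weights are $Q'$-invariant, so $u(gx)=u(g)+u(x)$ for $g\in Q'$ and $x\in Q$. Thus $\psi:=u|_{Q'}$ is a homomorphism. By Lemma \ref{L.Schottky}(iii), $\psi(\alpha)=\psi(\beta)=0$. The function $u$ is $C_1$-Lipschitz, for a constant $C_1$ that does not depend on $Q'$.

We now make the choices, in the following order.
\begin{enumerate}
\item Let $\Theta$ be the set of edges of the segments $[o,\pi(yw)]$, for $y\in\mathcal{Y}$ and $w\in B(2M)$. Let $J$ be given by Lemma \ref{L.Pairs}.
\item Choose $R$ with $J\mathcal{Y}\subseteq B(R)$. Put $C_2=(4M+2C_1)R$ and $C_3=4C_2+2M+2C_1+1$.
\item Using separability of $H$, choose a finite index $Q''$ with $H\leq Q''\leq Q_1$ and $Q''\cap B(C_3+2R)\subseteq H$.
\item Let $Q'\leq Q''$ be given by Lemma \ref{L.Pairs}.
\end{enumerate}
The set $Z=Q''B(R)$ is the union of the \emph{zones} $gHB(R)$, indexed by the cosets $gH$ in $Q''$. By (3), the zones of distinct cosets are at distance greater than $C_3$.

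An \emph{$S$-path} is a sequence $x_0,\dots,x_l$ in $Q$ with $x_i^{-1}x_{i+1}\in S$. Its \emph{gain} is $u(x_l)-u(x_0)$. We make two estimates.

\medskip
\emph{An $S$-path with both endpoints in one zone has gain at least $-C_2$.} Write the endpoints as $gy$ and $ghy'$, with $g\in Q''$, $h\in H$ and $y,y'\in B(R)$. Then $h\in yS^*y'^{-1}$, so $\delta(h)\leq4R$. We compute $u(gh)-u(g)$ letter by letter. By Lemma \ref{L.Schottky}(iii), the increase of $c$ along any $Q_1$-translate of $[o,\alpha o]$ is either $0$ or $\chi(\alpha)$, and similarly for $\beta$. So a positive letter of $h$ contributes at least $0$, and an inverse letter contributes at least $-M$. By Lemma \ref{L.Schottky}(ii), $u(gh)-u(g)\geq-4MR$. The Lipschitz bound at the two endpoints gives the estimate.

\medskip
\emph{An $S$-path of length $l$ whose interior vertices lie outside $Z$ has gain at least $(l-1)/2-M-C_1$.} Let $x=gy\notin Z$, with $g\in Q_1$ and $y\in\mathcal{Y}$. Then $g\notin Q''J$. For $w\in B(2M)$, the edges of $[\pi(x),\pi(xw)]$ lie in $g\Theta$, so at most one of them has non-zero weight. Thus $|c(\pi(xw))-c(\pi(x))|\leq M$. The first step of the path has gain at least $-C_1$. Cut the remaining $l-1$ steps into $\lceil(l-1)/2M\rceil$ blocks of length at most $2M$; each block starts outside $Z$. Along these steps $\chi$ increases by $l-1$, while $c\circ\pi$ increases by at most $(l-1)/2+M$. This gives the estimate.

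\medskip
Now take an $S$-path with both endpoints in $Z$, and list its vertices in $Z$ in order. Suppose that exactly $k$ consecutive pairs in this list lie in different zones. The subpath between such a pair has length greater than $C_3$ and interior outside $Z$, so its gain is greater than $2C_2$. Each of the remaining $k+1$ subpaths has both endpoints in one zone. Therefore the total gain is at least $-C_2$ if $k=0$, and is greater than $2kC_2-(k+1)C_2\geq0$ if $k\geq1$. The second estimate also applies to the parts of an $S$-path before its first visit to $Z$ and after its last, and to $S$-paths that miss $Z$. So the gains of all $S$-paths are uniformly bounded below.

Suppose that $g=xpx^{-1}\in Q'$, with $p\in S^*$. For every $j\geq1$ there is an $S$-path from $x$ to $xp^j=g^jx$, and its gain is $j\psi(g)$. Hence $\psi(g)\geq0$, which is (i).

Suppose that $g\in Q'\cap S^*$ and $\psi(g)=0$. An $S$-path from $1$ to $g$ has both endpoints in $Z$ and has gain $0$, so $k=0$ for this path. Thus $1$ and $g$ lie in the same zone, which means that $g\in H$. Since $\delta(g)=0$, Lemma \ref{L.Schottky}(ii) gives (ii).
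\end{proof}

\section{The Non-Vanishing Criterion}\label{S.Criterion}

In the following statement, hyperbolicity is required only of the mapping torus of the quotient graph map, and not of $G_\phi$.

\begin{theorem}\label{T.Criterion}
Let $f:T\to T$ be a representative of $\phi$ on a free splitting, with quotient map $\bar f:Y\to Y$ and induced endomorphism $\bar\phi$ of $\pi_1Y$. Suppose that:
\begin{enumerate}
\item[(i)] every $\bar f^k$ is locally injective on the interior of every edge;
\item[(ii)] the length of $\bar f^k(e)$ grows exponentially for some edge $e$;
\item[(iii)] $\bar\phi$ is injective, and $G_{\bar\phi}$ is hyperbolic and cubulated.
\end{enumerate}
Then $\tau(\phi)>0$.
\end{theorem}

\begin{proof}
Put $G=G_\phi$, $Q=G_{\bar\phi}$ and $D=D_f$. Let $q:G\to Q$ be the natural surjection, which preserves height. By the \emph{$Q$-label} of a path we mean the image of its label under $q$.

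We first show that a path in $D$ is determined by its endpoints and its $Q$-label. Two paths from $i$ to $j$ with the same $Q$-label have the same length $k$. Their labels are $t^ky$ and $t^ky'$, where $y\equiv y'$ modulo $L$, because $F/L$ embeds in $Q$. They correspond to crossings of $ye_j$ and $y'e_j$ by $f^k(e_i)$, and these two edges have the same image in the tree $T/L$. By (i), the path $f^k(e_i)$ embeds in $T/L$. So the two crossings coincide, and the paths are equal.

By (ii), the number of paths of length $k$ in $D$ grows exponentially. So some vertex $v$ has two distinct first return paths. Concatenating them in the two possible orders gives distinct closed paths at $v$ of equal length. Their $Q$-labels $a,b$ are distinct and have the same height.

Apply Proposition \ref{P.Extremal}, with $S$ the set of $Q$-labels of arrows, to obtain $\alpha,\beta,Q'$ and $\psi$. Let $G'=q^{-1}(Q')$, and let $D'$ be the corresponding cover of $D$. The words $\alpha,\beta$ define closed paths at $v$, and these lift to closed paths at $(1,v)$. Their labels freely generate a free group, since their $Q$-labels do.

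On every non-trivial closed path of $D'$ the height is positive, and $\psi\circ q$ is non-negative by Proposition \ref{P.Extremal}(i). If $\psi\circ q$ vanishes on a closed path at $(1,v)$, then by Proposition \ref{P.Extremal}(ii) its $Q$-label is a positive word in $\alpha,\beta$. By the uniqueness proved above, the path is the corresponding concatenation. Conversely, $\psi\circ q$ vanishes on all such concatenations. So Lemma \ref{L.Eight} applies to $D'$. By Proposition \ref{P.Formula} and \eqref{E.Cover},
$$\tau(\phi)\geq\log\Delta(D)=\frac{\log\Delta(D')}{[G:G']}\geq\frac{\log(2/\sqrt3)}{[G:G']}>0.\qedhere$$
\end{proof}

This already settles the case studied in \cite{Re10}.

\begin{cor}
If $n\geq2$ and $\phi:F_n\to F_n$ is irreducible and non-surjective, then $\tau(\phi)>0$.
\end{cor}

\begin{proof}
By \cite{Re10}, the stable tree $T$ of $\phi$ is free and simplicial, and $\phi$ is induced by an expanding immersion of $T/F$ with irreducible transition matrix. Here $\bar\phi=\phi$. The group $G_\phi$ is hyperbolic by \cite{Mu20}, and it is cubulated by Theorem \ref{T.HW}.
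\end{proof}

\section{Automorphisms}\label{S.Aut}

We recall the results needed to produce a hyperbolic quotient.

Every outer automorphism of $F$ has a positive power that is represented by a \emph{CT} \cite{FH11}. This is a relative train track map \cite{BH92} of a graph $\Gamma$ without vertices of valence one, with an invariant filtration $\emptyset=\Gamma_0\subset\dots\subset\Gamma_s=\Gamma$. No invariant free factor system lies strictly between those carried by $\Gamma_{i-1}$ and $\Gamma_i$. The automorphism grows exponentially exactly when there is an exponentially growing stratum. Each such stratum has a primitive transition matrix, and it determines an attracting lamination $\Lambda$. A conjugacy class that is weakly attracted to $\Lambda$ grows exponentially \cite{BFH00}.

\begin{theorem}\label{T.HM}\cite[Theorem F and Part I, Section 2]{HM20}
Let $\phi$ be represented by a CT, and let $\Lambda$ be the lamination of an exponentially growing stratum. One of the following holds.
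\begin{enumerate}
\item[(i)] ($\Lambda$ is geometric.) Up to an inner automorphism, $\phi$ preserves a subgroup $\pi_1\Sigma\leq F$, where $\Sigma$ is a compact surface with boundary, and acts on it as a pseudo-Anosov homeomorphism.
\item[(ii)] The conjugacy classes that are not weakly attracted to $\Lambda$ are exactly those carried by a certain proper, $\phi$-invariant free factor system.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T.RelHyp}\cite{DL22,Gh23}
If $\phi$ is an exponentially growing automorphism, then $G_\phi$ is hyperbolic relative to the mapping tori of the maximal polynomially growing subgroups of $F$.
\end{theorem}

\begin{theorem}\label{T.Fill}\cite{Os07,GM08}
Let $G$ be hyperbolic relative to $P_1,\dots,P_k$. There is a finite subset of $G\setminus\{1\}$ such that, if the subgroups $N_i\lhd P_i$ avoid this subset and each $P_i/N_i$ is hyperbolic, then $G/\langle\langle N_1,\dots,N_k\rangle\rangle$ is hyperbolic.
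\end{theorem}

\begin{theorem}\label{T.Aut}
An automorphism $\phi$ of $F$ has $\tau(\phi)>0$ if and only if it grows exponentially.
\end{theorem}

\begin{proof}
If $\phi$ grows polynomially, then $\tau(\phi)=0$ by \cite{Cl17}. Suppose that $\phi$ grows exponentially. We induct on the rank. By Lemma \ref{L.Reduce}, we may assume that $\phi$ grows polynomially on every proper free factor whose conjugacy class is periodic, and that $\phi$ is represented by a CT.

An exponentially growing stratum lies in one component of its filtration element. This component carries an invariant free factor on which $\phi$ grows exponentially, so it is all of $\Gamma$. Thus the top stratum is the only exponentially growing one. Let $\Lambda$ be its lamination.

Suppose that $\Lambda$ is geometric. By Hall's theorem, $\pi_1\Sigma$ is a free factor of a finite index subgroup of $F$, and this finite index subgroup is preserved by a power of $\phi$. The mapping torus of a pseudo-Anosov homeomorphism is a hyperbolic 3-manifold of finite volume, so its $L^2$-torsion is negative \cite{LS99}. Lemma \ref{L.Reduce} gives $\tau(\phi)>0$.

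So assume that (ii) of Theorem \ref{T.HM} holds. Circuits in $\Gamma_{s-1}$ are not attracted to $\Lambda$. Hence the free factor system in (ii) carries the one given by $\Gamma_{s-1}$, and since it is proper and invariant, the two are equal. Let $T$ be the free splitting obtained from the universal cover of $\Gamma$ by collapsing each component of the preimage of $\Gamma_{s-1}$. An element of $F$ grows polynomially if it is elliptic in $T$, and exponentially otherwise. So the maximal polynomially growing subgroups are the non-trivial groups $F_v$. By Theorem \ref{T.RelHyp}, $G_\phi$ is hyperbolic relative to finitely many subgroups $P_v=F_v\rtimes\Z$.

The CT induces a representative $f:T\to T$. It is a train track, because edges of the top stratum do not cancel when iterates of such edges are tightened \cite[Lemma 5.8]{BH92}. The lengths of the paths $f^k(e)$ grow exponentially.

We claim that there is a finite set $E\subseteq F\setminus\{1\}$ with the following property: if $N\leq F$ is characteristic and misses $E$, then the two directions of a taken turn never lie in the same $N$-orbit. Every taken turn is the image under some $Df^j$, $j\geq0$, of a turn crossed by a path $f(e)$. Turns of the latter kind fall into finitely many orbits; let $\{d,d'\}$ run over representatives. If $Df^jd$ and $Df^jd'$ lie in different $F$-orbits for all $j$, there is nothing to arrange. Otherwise take the least $j$ with $Df^jd'=xDf^jd$ for some $x\in F$. Then $x\neq1$, and we put $x$ into $E$. For $i\geq0$, the only element of $F$ sending $Df^{j+i}d$ to $Df^{j+i}d'$ is $\phi^i(x)$, and no conjugate of this element lies in $N$. This proves the claim.

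Choose a characteristic subgroup $N\leq F$ of finite index that misses both $E$ and the finite set of Theorem \ref{T.Fill}. Let $L$ be generated by all the groups $N\cap F_v$. Then $L$ is the normal closure in $G_\phi$ of the finitely many subgroups $N\cap F_v\lhd P_v$. The quotients $P_v/(N\cap F_v)$ are virtually cyclic, so $G_\phi/L$ is hyperbolic.

Now regard $T$ as a free splitting of $N$, and $f$ as a representative of $\phi|N$. The graph $Y=T/N$ has fundamental group $N/L$. The induced map on $N/L$ is an automorphism, and its mapping torus has finite index in $G_\phi/L$. So this mapping torus is hyperbolic, and it is cubulated by Theorem \ref{T.HW}. By the claim, each path $f^k(e)$ projects to a locally injective path in $Y$. Theorem \ref{T.Criterion} gives $\tau(\phi|N)>0$, and hence $\tau(\phi)>0$.
\end{proof}

\section{Non-Surjective Endomorphisms}\label{S.End}

We use Mutanguha's relative version of the theorem of Reynolds.

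\begin{theorem}\label{T.Immersion}\cite{Mu21}
Let $\phi$ be injective and non-surjective. There is a representative $f:T\to T$ of $\phi$ on a free splitting such that:
\begin{enumerate}
\item[(i)] $f$ is injective, and the length of $f^k(e)$ tends to infinity for every edge $e$;
\item[(ii)] $\phi(F_v)=F_{f(v)}$ whenever the image of $v$ in $T/F$ is periodic.
\end{enumerate}
\end{theorem}

In \cite{Mu21}, property (ii) takes the following form: the vertex groups carry a free factor system that $\phi$ permutes up to conjugacy, and a power of $\phi$ maps them into this system. For periodic $v$ with $F_v\neq1$, a power of $\phi$, adjusted by an inner automorphism, then maps $F_v$ injectively into a subgroup $A\leq F_v$ and maps $A$ onto itself. So $F_v=A$, and (ii) follows.

\begin{theorem}\label{T.End}
If $\phi$ is injective and non-surjective and has no expanding invariant circle, then $\tau(\phi)>0$.
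\end{theorem}

\begin{proof}
Let $f:T\to T$ be given by Theorem \ref{T.Immersion}. From now on we use only properties (i) and (ii) and the absence of expanding circles.

We will twice use the following \emph{restriction}. Let $Y'$ be a connected, $\bar f$-invariant subgraph of $T/F$, and let $T'$ be a component of its preimage. After composing with an inner automorphism, we may assume that $f(T')\subseteq T'$. The stabilizer of $T'$ is then an invariant free factor that contains $F_v$ for all $v\in T'$, and $T'$ is a free splitting of it with quotient $Y'$. Our three assumptions pass to this free factor, and by Lemma \ref{L.Reduce} it suffices to prove positivity there.

\medskip
\emph{Step 1: reduction to a primitive transition matrix.} Take a strongly connected component of $D_f$ with no outgoing arrows. After passing to a power of $\phi$ and choosing again, it has a primitive transition matrix. Its edges then form a connected invariant subgraph, and we restrict to it. So we may assume that the transition matrix of $f$ is primitive. By (i), the lengths of the paths $f^k(e)$ grow exponentially.

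Every edge now occurs in the image of some edge, up to translation. So a turn crossed by some $f^k(e)$ is crossed by some $f^{k'}(e')$ for each $k'\geq k$, and the set of taken turns does not change under passing to powers. Passing to a power, we assume that $f(v)$ has periodic image in $T/F$ for every vertex $v$.

\medskip
\emph{Step 2: some direction $d$ lies in two distinct taken turns $\{d,d'\}$ and $\{d,d''\}$.} By primitivity, every direction lies in at least one taken turn. Suppose that each lies in exactly one. Then the taken turns link the edges of $T$ into an $F$-invariant family of edge-disjoint lines, and $f$ maps each of these lines onto another. There are finitely many orbits of edges, and edge stabilizers are trivial. So there are finitely many orbits of lines, and each line has infinite cyclic stabilizer. Some power of $f$, composed with an element of $F$, therefore preserves a line, with stabilizer $\langle w\rangle$ say. The corresponding endomorphism sends $w$ to a power $w^j$, and $|j|\geq2$ by (i). This is an expanding invariant circle, a contradiction.

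\medskip
\emph{Step 3: a finite cover on which $\bar f$ is an immersion.} Let $k$ be large. If $v$ has periodic image in $T/F$, let $N_v$ be the intersection of all subgroups of index at most $k$ in $F_v$. Otherwise, put $N_v=F_v\cap\phi^{-1}(N_{f(v)})$. The $N_v$ form an equivariant family of finite index normal subgroups of the $F_v$. By (ii),
\begin{equation}\label{E.Compatible}
N_v=F_v\cap\phi^{-1}(N_{f(v)})\qquad\text{for all }v.
\end{equation}
For large $k$, the directions $d'$ and $d''$ of Step 2 lie in different $N_v$-orbits, where $v$ is their initial vertex.

We claim that, for large $k$ and all $v$, the map $Df$ induces an injection from $N_v$-orbits of directions at $v$ to $N_{f(v)}$-orbits of directions at $f(v)$. There are finitely many orbits of vertices, so we may fix $v$. Fix also representatives for the finitely many $F_v$-orbits of directions at $v$. It suffices to compare two directions $d_1$ and $xd_2$, where $d_1,d_2$ are representatives and $x\in F_v$. We may suppose that $Df(d_2)=yDf(d_1)$ for some $y\in F_{f(v)}$. The two images then lie in the same $N_{f(v)}$-orbit exactly when $\phi(x)y\in N_{f(v)}$.

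If $d_1=d_2$, then $y=1$, and the claim follows from \eqref{E.Compatible}. If $d_1\neq d_2$, then $y\notin\phi(F_v)$, because $f$ is injective. Finitely generated subgroups of free groups are separable, so $y\notin\phi(F_v)N_{f(v)}$ for large $k$. This proves the claim.

Let $L$ be generated by the groups $N_v$, so that $\phi(L)\leq L$. The quotient $F/L$ is the fundamental group of a finite graph of groups with vertex groups $F_v/N_v$, so it is virtually free. Let $N_0/L$ be a fully invariant, torsion-free subgroup of finite index in $F/L$. Then $\phi(N_0)\leq N_0$ and $N_0\cap F_v=N_v$. Put $N=\bigcup_j\phi^{-j}(N_0)$, an increasing union. This is a finite index normal subgroup of $F$ with $\phi^{-1}(N)=N$, and $N\cap F_v=N_v$ by \eqref{E.Compatible}.

By the claim, $f$ induces an immersion $\bar f$ of the finite graph $Y=T/N$. The directions $d'$ and $d''$ have distinct images in $Y$.

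\medskip
\emph{Step 4: a hyperbolic quotient.} The endomorphism $\phi$ induces a bijection of $F/N$. So the digraph of transitions between edges of $Y$ is a finite covering of the digraph of transitions between edges of $T/F$. A finite covering of a strongly connected digraph is a disjoint union of strongly connected digraphs. After passing to a power, each of these is primitive. Let $Y'\subseteq Y$ be the connected invariant subgraph corresponding to the one that contains the image of $d$. There are no transitions between $Y'$ and the other edges of $Y$. Hence both turns of Step 2 project to turns that are crossed by iterates of edges of $Y'$.

Pass to $N$ and restrict to $Y'$. The quotient map is now an expanding immersion $g:Y'\to Y'$ with primitive transition matrix. It induces an injective endomorphism $\theta$ of $\pi_1Y'$, and some direction of $Y'$ lies in two distinct taken turns. By Theorems \ref{T.Hyp}, \ref{T.HW} and \ref{T.Criterion}, it remains to show that $\theta$ has no invariant circle.

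Suppose that it has one, given by $w\in\pi_1Y'$. Let $\ell$ be the axis of $w$ in the universal cover of $Y'$. Some lift $h$ of a power of $g$ satisfies $h(\ell)=\ell$. The map $h$ is injective, and it sends translates of $\ell$ onto translates of $\ell$. Distinct translates of $\ell$ intersect in segments of uniformly bounded length. If two of them shared an edge $e$, then their images under $h^j$ would be distinct translates sharing $h^j(e)$, which is impossible for large $j$. So the translates of $\ell$ are edge-disjoint, and by primitivity they cover every edge. Each path $h^j(e)$ therefore lies in a single translate. It follows that each direction lies in at most one taken turn, a contradiction.
\end{proof}

We finish with the consequences for hyperbolic groups.

\begin{cor}\label{C.Hyp}
We have $\rho^{(2)}(G)<0$ in each of the following cases:
\begin{enumerate}
\item[(i)] $G=G_\phi$ is hyperbolic;
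\item[(ii)] $G$ is an $L^2$-acyclic, cubulated hyperbolic group of cohomological dimension two.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), $\phi$ has no invariant circle. If $\phi$ is non-surjective, Theorem \ref{T.End} applies. If $\phi$ is an automorphism, then it has no non-trivial periodic conjugacy class, so it grows exponentially and Theorem \ref{T.Aut} applies.

In (ii), $G$ is virtually special \cite{Ag13}, and hence virtually RFRS \cite{Ag08}. Since its $L^2$-Betti numbers vanish, a finite index subgroup of $G$ maps onto $\Z$ with kernel of type $FP_2(\mathbb{Q})$, by the fibering theorem of Kielak and Fisher \cite{Ki20,Fi24}. By Fel'dman's theorem \cite{Fe71}, the kernel has rational cohomological dimension at most one. It is finitely generated, torsion-free and non-trivial, so it is free of finite positive rank \cite{Du79}. Now apply (i).
\end{proof}

\begin{thebibliography}{99}

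\bibitem{Ag08} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{AGHK} N. Andrew, Y. Guerch, S. Hughes and M. Kudlinska, \emph{Homology growth of polynomially growing mapping tori}, preprint (2023).

\bibitem{Ar67} W. Arveson, \emph{Analyticity in operator algebras}, Amer. J. Math. 89 (1967).

\bibitem{BA22} F. Ben Aribi, \emph{Fuglede--Kadison determinants over free groups and Lehmer's constants}, Confluentes Math. 14 (2022).

\bibitem{BFH22} F. Ben Aribi, S. Friedl and G. Herrmann, \emph{The leading coefficient of the $L^2$-Alexander torsion}, Ann. Inst. Fourier 72 (2022).

\bibitem{BFH00} M. Bestvina, M. Feighn and M. Handel, \emph{The Tits alternative for $Out(F_n)$ I}, Ann. of Math. 151 (2000).

\bibitem{BH92} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992).

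\bibitem{BS05} A. Borisov and M. Sapir, \emph{Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms}, Invent. Math. 160 (2005).

\bibitem{CS11} P.-E. Caprace and M. Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).

\bibitem{Cl17} M. Clay, \emph{$\ell^2$-torsion of free-by-cyclic groups}, Q. J. Math. 68 (2017).

\bibitem{Cl21} M. Clay, \emph{Chain flaring and $L^2$-torsion of free-by-cyclic groups}, preprint (2021).

\bibitem{DHKT} F. Dahmani, S. Hughes, M. Kudlinska and N. Touikan, \emph{Free-by-cyclic groups are conjugacy separable}, preprint (2025).

\bibitem{DL22} F. Dahmani and R. Li, \emph{Relative hyperbolicity for automorphisms of free products and free groups}, J. Topol. Anal. 14 (2022).

\bibitem{DL07} W. Dicks and P. Linnell, \emph{$L^2$-Betti numbers of one-relator groups}, Math. Ann. 337 (2007).

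\bibitem{Du79} M. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. 38 (1979).

\bibitem{FH11} M. Feighn and M. Handel, \emph{The recognition theorem for $Out(F_n)$}, Groups Geom. Dyn. 5 (2011).

\bibitem{Fe71} G. Fel'dman, \emph{On the homological dimension of group algebras of solvable groups}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

\bibitem{Fi24} S. Fisher, \emph{Improved algebraic fibrings}, Compos. Math. 160 (2024).

\bibitem{Fr82} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).

\bibitem{Gh23} P. Ghosh, \emph{Relative hyperbolicity of free-by-cyclic extensions}, Compos. Math. 159 (2023).

\bibitem{GMRS} R. Gitik, M. Mitra, E. Rips and M. Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem{GM08} D. Groves and J. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

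\bibitem{Ha20} A. Hadari, \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}, Geom. Topol. 24 (2020).

\bibitem{HW15} M. Hagen and D. Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the general case}, Geom. Funct. Anal. 25 (2015).

\bibitem{HW16} M. Hagen and D. Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the irreducible case}, Duke Math. J. 165 (2016).

\bibitem{HaW08} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{HM20} M. Handel and L. Mosher, \emph{Subgroup decomposition in $Out(F_n)$}, Mem. Amer. Math. Soc. 264 (2020).

\bibitem{Ka00} I. Kapovich, \emph{Mapping tori of endomorphisms of free groups}, Comm. Algebra 28 (2000).

\bibitem{Ki20} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Le09} G. Levitt, \emph{Counting growth types of automorphisms of free groups}, Geom. Funct. Anal. 19 (2009).

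\bibitem{LT14} H. Li and A. Thom, \emph{Entropy, determinants, and $L^2$-torsion}, J. Amer. Math. Soc. 27 (2014).

\bibitem{Li17} Y. Liu, \emph{Degree of $L^2$-Alexander torsion for 3-manifolds}, Invent. Math. 207 (2017).

\bibitem{Li20} Y. Liu, \emph{Virtual homological spectral radius of surface automorphisms}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Lu02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{LS99} W. L\"uck and T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999).

\bibitem{Mi06} A. Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra 304 (2006).

\bibitem{Mi23} A. Minasyan, \emph{On double coset separability and the Wilson--Zalesskii property}, Bull. Lond. Math. Soc. 55 (2023).

\bibitem{Mu20} J. P. Mutanguha, \emph{Irreducible nonsurjective endomorphisms of $F_n$ are hyperbolic}, Bull. Lond. Math. Soc. 52 (2020).

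\bibitem{Mu21} J. P. Mutanguha, \emph{The dynamics and geometry of free group endomorphisms}, Adv. Math. 384 (2021), arXiv:2005.11896.

\bibitem{Os07} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem{Re10} P. Reynolds, \emph{Dynamics of irreducible endomorphisms of $F_n$}, arXiv preprint (2010).

\bibitem{Wi04} D. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).

\end{thebibliography}

\end{document}
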